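\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumitem}
\usepackage[marginratio=1:1,height=620pt]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\re{\operatorname{Re}}
\newcommand\inter{\operatorname{int}}

\begin{document}

\title[Rotation numbers in the plane and the punctured plane]{On the rotation numbers of Siegel discs and Herman rings of transcendental functions}
\author{Claude}
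\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irrational number is the rotation number of a Siegel disc of a transcendental entire function. In particular, the Brjuno condition is not necessary for the linearisability of non-linear entire functions, so the analogue for entire functions of a conjecture of Douady is false. The Siegel disc is unbounded, and its Riemann map can be taken arbitrarily close to any given univalent function that fixes the origin.

We deduce that every irrational number is also the rotation number of a Herman ring of a transcendental self-map of the punctured plane.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a non-linear entire function, or a \emph{transcendental self-map} of the punctured plane $\C^*:=\C\setminus\{0\}$, by which we mean a holomorphic map $\C^*\to\C^*$ with essential singularities at $0$ and $\infty$. The \emph{Fatou set} of $f$ is the largest open set on which the iterates $f^n$ form a normal family, and its components are the \emph{Fatou components}. This paper is about invariant Fatou components on which $f$ is conformally conjugate to a rotation
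\[
w\mapsto\lambda w,\qquad\text{where }\lambda=e^{2\pi i\theta}\text{ and }\theta\in\R\setminus\mathbb{Q}.
\]
Such a component is a \emph{Siegel disc} if it is simply connected and a \emph{Herman ring} if it is doubly connected, and $\theta$ is its \emph{rotation number}. General background can be found in \cite{bergweiler}.

Let $q_n$ be the denominators of the continued fraction convergents of $\theta$. Then $\theta$ is a \emph{Brjuno number} if
\[
\sum_{n}\frac{\log q_{n+1}}{q_n}<\infty.
\]
Extending a theorem of Siegel \cite{siegel}, Brjuno \cite{brjuno} showed that under this condition every fixed point of multiplier $\lambda$ is linearisable, and so lies in a Siegel disc. Yoccoz \cite{yoccoz} proved that $\lambda z+z^2$ is not linearisable at $0$ for any other irrational $\theta$. Douady \cite{douady} conjectured that the Brjuno condition is necessary for all rational maps of degree at least two; see \cite{perez-marco,geyer19} for proofs for large classes of polynomials.

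There are, of course, non-linear linearisable \emph{germs} with any rotation number: we need only conjugate the rotation by a univalent map. The problem is whether such a germ can be defined globally, and this problem has also been studied for transcendental functions. Geyer \cite{geyer01} showed that $\lambda ze^{z}$ is linearisable at $0$ only if $\theta$ is a Brjuno number, and Okuyama \cite{okuyama} reached the same conclusion for a class of structurally finite entire functions. To our knowledge, it has remained open whether any non-linear entire function has a Siegel disc whose rotation number is not a Brjuno number.

Our first result shows that there is no arithmetic restriction at all.

\begin{theorem}\label{thm:main}
For every irrational number $\theta$, there is a transcendental entire function that has an invariant Siegel disc with rotation number $\theta$.
\end{theorem}

In fact such functions are abundant, and they can be chosen so that the fixed point has no other preimage. Theorem~\ref{thm:main} is contained in the following statement.

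\begin{theorem}\label{thm:dense}
Let $\theta$ be irrational, and let $h_*:\D\to\C$ be univalent with $h_*(0)=0$. Suppose that $0<r<1$ and $\varepsilon>0$. Then there is a non-constant entire function $g$, with $g(0)=0$, such that
\[
f(z):=e^{2\pi i\theta}z\exp g(z)
\]
has an unbounded Siegel disc $U$ containing $0$, and there is a conformal map $h$ of $\D$ onto $U$ with $h(0)=0$ and
\[
|h(w)-h_*(w)|<\varepsilon,\quad\text{for }|w|\leqslant r.
\]
\end{theorem}

\begin{remark}
We give no bound on the growth of $f$. No bound independent of $\theta$ is possible; in particular, for some $\theta$ every function as in Theorem~\ref{thm:main} has infinite order (see Example~\ref{ex:growth}).
\end{remark}

Entire functions have no Herman rings, but transcendental self-maps of $\C^*$ may have one; a recent account of Herman rings is \cite{cgn}. The standard examples belong to the complex Arnol'd family $z\mapsto e^{i\alpha}ze^{\beta(z-1/z)/2}$, and Geyer \cite{geyer01} proved that the non-linear circle diffeomorphisms in this family can be analytically linearisable only for Brjuno rotation numbers. Again, the restriction disappears in the full class.

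\begin{theorem}\label{thm:herman}
For every irrational number $\theta$, there is a transcendental self-map of $\C^*$ that preserves the unit circle, and has a Herman ring with rotation number $\theta$ containing this circle.
\end{theorem}

Lifting this map by $z\mapsto e^{2\pi iz}$ gives the following.

\begin{corollary}
For every irrational number $\theta$, there is a non-constant entire function $P$ of period one, real on $\R$, such that $x\mapsto x+P(x)$ is a diffeomorphism of $\R/\Z$ that is analytically conjugate to $x\mapsto x+\theta$.
\end{corollary}

Our proof uses approximation theory, as does the construction by Evdoridou, Mart\'i-Pete and Sixsmith \cite[Theorem~1.4]{ems} of a doubly connected Baker domain in $\C^*$. They prescribe the dynamics on a set that surrounds the origin and is joined to the essential singularity at $\infty$, and they approximate the \emph{logarithm} of the model map, so that no zeros are created. We also approximate a logarithm, but our model is a rotation rather than a translation. The difficulty is that a Baker domain survives the error of approximation, whereas a rotation with a non-Brjuno angle in general does not. We overcome this by using the part of the disc that leads towards $\infty$. Up to a change of coordinates, the whole error can be moved by finitely many rotations onto a short arc of the boundary of the disc, and then cancelled by a Cauchy integral over that arc. No small divisors appear, and the new singularities lie only on the arc. We then push the arc towards $\infty$ by quasiconformal surgery, and repeat.

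\begin{remarks}\mbox{}
\begin{enumerate}[label=(\roman*)]
\item Successive approximation was introduced into transcendental dynamics by Eremenko and Lyubich \cite{el}. P\'erez-Marco \cite{perez-marco} and Ch\'eritat \cite{cheritat} constructed irrationally indifferent fixed points with unusual properties, the latter by means of Runge's theorem; their maps are not required to be entire.
\item The device of dragging a boundary point along an arc until it is exposed is modelled on work of Forstneri\v{c} and Wold \cite{fw} in several complex variables; here it has to commute with the dynamics. The surgery that leads from Theorem~\ref{thm:dense} to Theorem~\ref{thm:herman} is due to Shishikura \cite{shishikura}; see also \cite{geyer01,bf}.
\end{enumerate}
\end{remarks}

\noindent\textbf{Structure.} In Section~\ref{sec:function} we enlarge the domain of a linearisable map, under the assumption that its invariant disc reaches far enough. In Section~\ref{sec:disc} we make the disc reach further, and prove Theorem~\ref{thm:dense}. Section~\ref{sec:growth} concerns growth, and Section~\ref{sec:herman} contains the proof of Theorem~\ref{thm:herman}.

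\medskip
\noindent\textbf{Notation.} Throughout, $\theta$ is irrational and $\lambda:=e^{2\pi i\theta}$. We write $D(a,r)$ for the open disc with centre $a$ and radius $r$, and set
\[
\D:=D(0,1),\qquad \T:=\partial\D,\qquad K_R:=\overline{D(0,R)}.
\]
For a function $u$, we denote the function $w\mapsto u(\lambda w)$ by $u_\lambda$.

\section{Extending the function}\label{sec:function}

The function in Theorem~\ref{thm:dense} will be a limit of maps that are exactly linearisable, but not entire. For $R>0$, an \emph{$R$-model} is a pair $(f,h)$ such that
\begin{enumerate}[label=(M\arabic*)]
\item $h$ is univalent in a neighbourhood of $\overline{\D}$, and $h(0)=0$;
\item $f$ is holomorphic in a simply connected domain $\Omega\supseteq K_R\cup h(\overline{\D})$, and vanishes only at $0$;
\item $f(h(w))=h(\lambda w)$, for $w\in\overline{\D}$.
\end{enumerate}
We call $\Delta:=h(\D)$ the \emph{disc} of the model. Note that $f'(0)=\lambda$, and that an $R$-model is also a $\rho$-model for $\rho<R$. We say that $\rho$-models $(f_k,h_k)$ \emph{converge on $K_\rho$} to $(f,h)$ if $f_k\to f$ uniformly on $K_\rho$ and $h_k\to h$ locally uniformly in $\D$. By a diagonal argument, a limit of limits is again a limit.

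The aim of this section is the following approximation theorem.

\begin{theorem}\label{thm:extend-f}
Let $0<\rho<R$, and let $(f,h)$ be a $\rho$-model whose disc is not contained in $K_R$. Then $(f,h)$ is the limit on $K_\rho$ of a sequence of $R$-models whose discs are not contained in $K_R$.
\end{theorem}

We need two facts from functional analysis. For the first see \cite[Chapter~IV, Theorem~5.26]{kato}; the second is due to Graves \cite{graves}.

\begin{lemma}\label{lem:fa}
Let $X$ and $Y$ be Banach spaces.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sum of a surjective bounded operator and a compact operator from $X$ to $Y$ has closed range of finite codimension.
\item If a $C^1$ map from an open subset of $X$ to $Y$ has surjective derivative at a point $x$, then the image of every neighbourhood of $x$ is a neighbourhood of the image of $x$.
\end{enumerate}
\end{lemma}

Let $A$ be the Banach algebra of functions $\varphi(w)=\sum_{n\in\Z}c_nw^n$ on $\T$ for which
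\[
\|\varphi\|:=\sum_{n\in\Z}(1+|n|)|c_n|<\infty.
\]
It contains all $C^\infty$ functions. Let $A^+$ be the closed subalgebra where $c_n=0$ for $n<0$; its elements extend to $C^1$ functions on $\overline{\D}$ that are holomorphic in $\D$. The projection $\Pi:A\to A^+$ that deletes the negative powers is bounded, commutes with rotations, and is given by
\[
\Pi\varphi(w)=\frac1{2\pi i}\int_\T\frac{\varphi(\zeta)}{\zeta-w}\,d\zeta,\quad\text{for }w\in\D.
\]
For a non-degenerate closed arc $\Gamma\subseteq\T$, let $A_\Gamma$ be the closed ideal of functions in $A$ that vanish outside $\Gamma$.

The next lemma takes the place of an estimate on small divisors.

\begin{lemma}\label{lem:cohom}
For every $\varphi\in A^+$ there exist $u\in A^+$ and $\tau\in A_\Gamma$ such that
\[
\varphi=\Pi\tau-(u_\lambda-u).
\]
\end{lemma}
\begin{proof}
Since $\theta$ is irrational, there is $N\in\N$ such that the interiors of the arcs $\lambda^j\Gamma$, $0\leqslant j\leqslant N$, cover $\T$. Using a smooth partition of unity, write $\varphi=\sum_{j=0}^N\varphi_j$, where $\varphi_j\in A$ vanishes outside $\lambda^j\Gamma$. Set
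\[
\tau(w):=\sum_{j=0}^N\varphi_j(\lambda^jw)\quad\text{and}\quad
y(w):=\sum_{j=1}^N\sum_{l=0}^{j-1}\varphi_j(\lambda^lw).
\]
Then $\tau\in A_\Gamma$ and, by telescoping, $y_\lambda-y=\tau-\varphi$. Apply $\Pi$, and take $u:=\Pi y$.
\end{proof}

Suppose that $H\in A^+$ is injective on $\overline{\D}$, and that $\sigma\in A_\Gamma$. The Cauchy integral
\begin{equation}\label{eq:E}
E_{H,\sigma}(z):=\frac1{2\pi i}\int_\Gamma\frac{\sigma(\zeta)H'(\zeta)}{H(\zeta)-z}\,d\zeta
\end{equation}
is holomorphic in $\C\setminus H(\Gamma)$. We define $C_H\sigma:=E_{H,\sigma}\circ H$ in $\D$. Because the arc of integration moves with $H$, this operator does not lose derivatives.

\begin{lemma}\label{lem:cauchy}
Let $h$ be univalent in a neighbourhood of $\overline{\D}$. Then $h$ has a neighbourhood $\mathcal N$ in $A^+$ such that every $H\in\mathcal N$ is injective on $\overline{\D}$, and $(H,\sigma)\mapsto C_H\sigma$ is a holomorphic map from $\mathcal N\times A_\Gamma$ to $A^+$.
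\end{lemma}
\begin{proof}
Let $\mathcal W$ be the Banach algebra of series $\sum c_{jl}\zeta^jw^l$, over $j\in\Z$ and $l\geqslant0$, with finite norm $\sum|c_{jl}|$, and let $\mathcal W^+$ be the subalgebra of series in which only $j\geqslant0$ occurs. The divided difference
\[
[H](\zeta,w):=\frac{H(\zeta)-H(w)}{\zeta-w}
\]
defines a bounded linear map $A^+\to\mathcal W^+$, since $[w^n]$ has norm $n$. The function $[h]$ is holomorphic and zero-free near $\overline{\D}\times\overline{\D}$, and so is invertible in $\mathcal W^+$. Hence, for $H$ in a neighbourhood $\mathcal N$ of $h$, the element $[H]$ is invertible in $\mathcal W^+$ and $1/[H]$ depends holomorphically on $H$. In particular, $[H]$ has no zeros in $\overline{\D}\times\overline{\D}$, so $H$ is injective on $\overline{\D}$.

Let $\ell^1$ be the Banach algebra of power series in $w$ with absolutely summable coefficients. The operator
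\[
\mathcal TG(w):=\frac1{2\pi i}\int_\T\frac{G(\zeta,w)}{\zeta-w}\,d\zeta,\quad\text{for }w\in\D,
\]
sends $\zeta^jw^l$ to $w^{j+l}$ if $j\geqslant0$, and to $0$ otherwise. So it is bounded from $\mathcal W$ to $\ell^1$. Now
\[
C_H\sigma=\mathcal T\Bigl(\frac{\sigma(\zeta)H'(\zeta)}{[H]}\Bigr)
\quad\text{and}\quad
(C_H\sigma)'=H'\cdot\mathcal T\Bigl(\frac{\sigma'(\zeta)}{[H]}\Bigr),
\]
where the second formula follows by differentiating under the integral sign and integrating by parts over $\T$. Both right-hand sides are holomorphic functions of $(H,\sigma)$ with values in $\ell^1$. Since $\|\varphi\|=\|\varphi\|_{\ell^1}+\|\varphi'\|_{\ell^1}$ on $A^+$, the result follows.
\end{proof}

These lemmas allow us to cancel the error in Runge's theorem exactly.

\begin{proof}[Proof of Theorem~\ref{thm:extend-f}]
Let $w_0\in\T$ be a point where $|h|$ attains its maximum on $\overline{\D}$. Then $|h(w_0)|>R$, so there is a closed arc $\Gamma\subseteq\T$ around $w_0$ on which $|h|>R$.

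By (M1) and (M2), we can write $h(w)=we^{v_0(w)}$ and $f(z)=\lambda ze^{g(z)}$, where $v_0$ is holomorphic near $\overline{\D}$, and $g$ is holomorphic in $\Omega$ with $g(0)=0$. Then (M3) becomes
\begin{equation}\label{eq:log}
(v_0)_\lambda-v_0=g\circ h.
\end{equation}
Choose $t>1$ such that $h$ is univalent near $K_t$ and $h(K_t)\subseteq\Omega$. Let $\mathcal H$ be the Banach space of functions that are continuous on $h(K_t)$ and holomorphic in its interior. Let $\mathcal P_d$ be the space of polynomials of degree at most $d$, where $d$ is chosen below. For $(v,\sigma,q,p)$ near $(v_0,0,0,g)$ in $A^+\times A_\Gamma\times\mathcal P_d\times\mathcal H$, define
\[
\Phi(v,\sigma,q,p):=v_\lambda-v-(p+q)\circ H-C_H\sigma,\quad\text{where }H(w):=we^{v(w)}.
\]
This is a holomorphic map with values in $A^+$. For the last term, this is Lemma~\ref{lem:cauchy}. For the term before it, we use Cauchy's formula
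\[
(p+q)\circ H=\frac1{2\pi i}\int_{h(\partial K_t)}(p+q)(z)\,(z-H)^{-1}\,dz,
\]
in which $z-H$ is invertible in $A^+$ for $H$ near $h$. By \eqref{eq:log}, $\Phi(v_0,0,0,g)=0$.

We claim that, for large $d$, the derivative $\mathcal L$ of $\Phi$ at this point with respect to $(v,\sigma,q)$ is surjective. The functions $a(w):=wh'(w)/h(w)$ and $b:=a_\lambda$ are holomorphic and zero-free near $\overline{\D}$, and differentiating \eqref{eq:log} gives
\[
b=a\cdot\bigl(1+h\cdot(g'\circ h)\bigr).
\]
Since $C_H0=0$ for all $H$, it follows that, for $u\in A^+$, $\tau\in A_\Gamma$ and $q\in\mathcal P_d$,
\[
\mathcal L(au,b\tau,q)=b\cdot(u_\lambda-u)-C_h(b\tau)-q\circ h.
\]
Moreover, $C_h(b\tau)=b\cdot(\Pi\tau+\mathcal K\tau)$, where
\[
\mathcal K\tau(w):=\frac1{2\pi i}\int_\T\left(\frac{b(\zeta)h'(\zeta)}{b(w)(h(\zeta)-h(w))}-\frac1{\zeta-w}\right)\tau(\zeta)\,d\zeta.
\]
The poles on the diagonal cancel, so this kernel is holomorphic near $\overline{\D}\times\overline{\D}$. Thus $\mathcal K$ maps $A_\Gamma$ boundedly into the bounded holomorphic functions on a disc of radius greater than one, and so $\mathcal K:A_\Gamma\to A^+$ is compact. By Lemma~\ref{lem:cohom} and Lemma~\ref{lem:fa}~(i), the functions
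\[
b\cdot(u_\lambda-u-\Pi\tau-\mathcal K\tau),\quad\text{for }u\in A^+\text{ and }\tau\in A_\Gamma,
\]
form a closed subspace $Y$ of finite codimension in $A^+$. The functions $q\circ h$, with $q$ a polynomial, are dense in $A^+$, as we see by applying Runge's theorem on $h(K_t)$ to the powers of $h^{-1}$. They therefore span the finite-dimensional space $A^+/Y$, and finitely many of them suffice. This proves the claim, and we fix such a value of $d$.

By Runge's theorem, there are polynomials $p_k$ that converge to $g$ locally uniformly in $\Omega$. By the claim, the map $(v,\sigma,q,p)\mapsto(\Phi(v,\sigma,q,p),p)$ has surjective derivative at $(v_0,0,0,g)$. So Lemma~\ref{lem:fa}~(ii) gives, for large $k$, solutions of
\begin{equation}\label{eq:solved}
\Phi(v_k,\sigma_k,q_k,p_k)=0,\quad\text{with }(v_k,\sigma_k,q_k)\to(v_0,0,0)\text{ as }k\to\infty.
\end{equation}
Set
\[
H_k(w):=we^{v_k(w)}\quad\text{and}\quad f_k(z):=\lambda z\exp\bigl(p_k(z)+q_k(z)+E_{H_k,\sigma_k}(z)\bigr).
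\]
Then $H_k\to h$ in $A^+$, the function $f_k$ is holomorphic in $\C\setminus H_k(\Gamma)$ and vanishes only at $0$, and \eqref{eq:solved} gives $f_k(H_k(w))=H_k(\lambda w)$ for $w\in\D$. For large $k$, the arcs $H_k(\Gamma)$ stay a definite distance from $K_R$. Hence $E_{H_k,\sigma_k}\to0$ uniformly on $K_R$, by \eqref{eq:E}, and so $f_k\to f$ uniformly on $K_\rho$.

Finally, take $s<1$ such that $|h(sw_0)|>R$. For large $k$, the modulus of $H_k(w_0)$ exceeds that of every point of the connected set $K_R\cup H_k(K_s)$. This set therefore misses both $H_k(\Gamma)$ and the radial ray from $H_k(w_0)$ to $\infty$. The union of this arc and this ray is closed, connected and unbounded, so its complementary components are simply connected. Hence $f_k$ and $w\mapsto H_k(sw)$ form an $R$-model for large $k$, and its disc is not contained in $K_R$. Letting $s\to1$ sufficiently slowly as $k\to\infty$ completes the proof.
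\end{proof}

\section{Extending the disc}\label{sec:disc}

This section contains the proof of Theorem~\ref{thm:dense}. In order to apply Theorem~\ref{thm:extend-f} repeatedly, we need to know that a disc that leaves $K_R$ can be made to reach as far as we wish.

\begin{theorem}\label{thm:extend-disc}
Let $0<\rho<R<R'$, and let $(f,h)$ be an $R$-model whose disc is not contained in $K_R$. Then $(f,h)$ is the limit on $K_\rho$ of a sequence of $\rho$-models whose discs are not contained in $K_{R'}$.
\end{theorem}

We shall attach thin fingers to the disc along a finite piece of an orbit on its boundary. We use the measurable Riemann mapping theorem in the following form (see \cite[Section~I.4]{lehto}, and \cite{bf} for its use in surgery).

\begin{lemma}\label{lem:mrmt}
If $\mu$ is measurable on $\C$ and $\|\mu\|_\infty<1$, then there is a unique quasiconformal homeomorphism $\phi^\mu$ of $\C$ that fixes $0$ and $1$ and has Beltrami coefficient $\mu$. If $\sup_k\|\mu_k\|_\infty<1$ and $\mu_k\to0$ almost everywhere, then $\phi^{\mu_k}$ and its inverse tend to the identity locally uniformly.
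\end{lemma}

Recall that if $Q$ is quasiregular on a domain $W$ and the pullback $Q^*\mu$ equals $\mu$ almost everywhere in $W$, then $\phi^\mu\circ Q\circ(\phi^\mu)^{-1}$ is holomorphic in $\phi^\mu(W)$.

The next lemma says that a finger can be drawn out with a dilatation that does not depend on its width. For $0<\eta<1/2$, let
\[
B^\eta:=\{\zeta:|\zeta|<2\eta,\ \re\zeta<0\}\quad\text{and}\quad
T^\eta:=B^\eta\cup\{x+iy:0\leqslant x<1,\ |y|<\eta\}.
\]

\begin{lemma}\label{lem:finger}
There is a homeomorphism $\psi_\eta:\overline{B^\eta}\to\overline{T^\eta}$ that is the identity on the semicircle $\overline{B^\eta}\cap\{|\zeta|=2\eta\}$, satisfies $\psi_\eta(0)=1$, and is quasiconformal in $B^\eta$ with dilatation bounded independently of $\eta$.
\end{lemma}
\begin{proof}
Rescale by $\ell:=1/\eta$, so that the half-disc has radius $2$ and the closed finger is $[0,\ell]\times[-1,1]$. In this proof $\zeta$ lies in the closed left half-plane. Put $\kappa:=e^{-\pi(\ell-1)/2}$.

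On $\{\kappa\leqslant|\zeta|\leqslant1\}$ we use the conformal map $\Lambda(\zeta):=-\frac2\pi\log(-\zeta)$, whose image is $[0,\ell-1]\times[-1,1]$. On $\{1\leqslant|\zeta|\leqslant2\}$ we use a bi-Lipschitz map onto the closed half-disc of radius $2$ that equals $\Lambda$ on the inner semicircle and the identity on the rest of the boundary. On $\{|\zeta|\leqslant\kappa\}$ we use $\ell-1+\beta(\zeta/\kappa)$, where $\beta$ is a bi-Lipschitz map of the closed unit half-disc onto $[0,1]\times[-1,1]$ that equals $\Lambda$ on the semicircle and satisfies $\beta(0)=1$. The three maps fit together, and the two bi-Lipschitz maps do not depend on $\eta$.
\end{proof}

Let $(f,h)$ be an $R$-model with disc $\Delta\not\subseteq K_R$. The analytic curves $\partial\Delta$ and $\partial K_R$ are distinct, and so meet in at most finitely many points. Let $L$ be the union of $K_R\cup\overline\Delta$ and its bounded complementary components. Since $\Delta$ meets the interior of $K_R$, the set $L$ is a closed Jordan domain with $\partial L\subseteq\partial\Delta\cup\partial K_R$. Since $\Omega$ is simply connected, $L\subseteq\Omega$.

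We say that $z\in\partial\Delta\setminus K_R$ is \emph{exposed} for the $R$-model if it is joined to $\infty$ by a path that meets $K_R\cup\overline\Delta$ only at $z$. The set of exposed points is $\partial L\setminus K_R$. It is open in $\partial\Delta$, and it is non-empty because it contains the points of $\partial\Delta$ of largest modulus.

\begin{lemma}\label{lem:surgery}
With this notation, let $w_0\in\T$, $m\geqslant1$ and $z_j:=h(\lambda^jw_0)$. Suppose that $z_0$ and $z_m$ are exposed, and that $z_j\in\inter L$ for $1\leqslant j<m$. Suppose also that $\gamma_1,\dots,\gamma_m:[0,1]\to\C$ are smooth regular curves, with $\gamma_j(0)=z_j$, such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\gamma_m$ is injective, is transversal to $\partial\Delta$ at $z_m$, and meets $L$ only at $z_m$;
\item for $1\leqslant j<m$, the curve $\gamma_j$ lies in $L$, contains no critical point of $f$, and satisfies $f\circ\gamma_j=\gamma_{j+1}$.
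\end{enumerate}
Let $0<\rho<R$. Then there are $\rho$-models $(f_k,h_k)$ converging on $K_\rho$ to $(f,h)$ such that, for $1\leqslant j\leqslant m$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $h_k(\lambda^jw_0)\to\gamma_j(1)$ as $k\to\infty$;
\item if $\gamma_j(1)\notin\inter L$, then $h_k(\lambda^jw_0)$ is exposed for the $\rho$-model $(f_k,h_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The fingers.} Each $\gamma_j$ is injective, since $f^{m-j}\circ\gamma_j=\gamma_m$, and meets $\overline\Delta$ only at $z_j$, since $f(\overline\Delta)=\overline\Delta$. These arcs are pairwise disjoint. Indeed, if $\gamma_l(s)=\gamma_j(t)$ with $l<j$, then $\gamma_m(t)=\gamma_{l+m-j}(s)\in L$. Hence $t=0$, and so $s=0$ and $z_l=z_j$, which is false.

By (a), the arc $\gamma_m$ extends to an orientation-preserving diffeomorphism $\chi_m$, defined on a neighbourhood of $[0,1]$ in $\C$, that sends the points with negative, zero and positive real part into $\Delta$, $\partial\Delta$ and $\C\setminus\overline\Delta$, respectively. By (b), after shrinking the neighbourhood we can lift $\chi_m$ to extensions $\chi_j$ of the other arcs $\gamma_j$, with the same properties and with
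\begin{equation}\label{eq:charts}
f\circ\chi_j=\chi_{j+1},\quad\text{for }1\leqslant j<m.
\end{equation}
We may assume that the maps $\chi_j$ are quasiconformal and have disjoint images.

From now on $\eta>0$ is small. For $1\leqslant j\leqslant m$, put $B_j:=\chi_j(B^\eta)$ and $T_j:=\chi_j(T^\eta)$, and also put
\[
B_0:=(f|_\Delta)^{-1}(B_1)\quad\text{and}\quad\Delta_\eta:=\Delta\cup T_1\cup\dots\cup T_m.
\]
As $\eta\to0$, the set $B_j$ shrinks to $z_j$, and $T_j$ shrinks to $\gamma_j$. Define $\Psi:\Delta\to\Delta_\eta$ to be $\chi_j\circ\psi_\eta\circ\chi_j^{-1}$ on $B_j$, for $1\leqslant j\leqslant m$, and the identity elsewhere. By Lemma~\ref{lem:finger}, $\Psi$ is quasiconformal with dilatation bounded independently of $\eta$. It extends to a homeomorphism between the closures, with $\Psi(z_j)=\gamma_j(1)$ for $1\leqslant j\leqslant m$. Since $f$ is a bijection of $\Delta$ that maps $B_{j-1}$ onto $B_j$, it follows from \eqref{eq:charts} that
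\begin{equation}\label{eq:agree}
\Psi\circ f\circ\Psi^{-1}=f\quad\text{on }\Delta_\eta\setminus(B_0\cup T_m).
\end{equation}

\emph{A quasiregular map.} Choose short disjoint closed arcs $\alpha_0,\alpha_m\subseteq\partial\Delta$ of exposed points, centred at $z_0$ and $z_m$. By pushing the rest of $\partial L$ slightly outwards, we obtain a Jordan domain $V$, independent of $\eta$, such that
\[
L\subseteq\overline V\subseteq\Omega,\qquad L\cap\partial V=\alpha_0\cup\alpha_m\qquad\text{and}\qquad\gamma_m\cap\overline V=\{z_m\}.
\]
Near $z_0$ and $z_m$, the domain $V$ coincides with $\Delta$. For small $\eta$ we have $T_j\subseteq V$ for $j<m$, and $T_m\cap V=B_m$. So $W:=V\cup\Delta_\eta$ consists of $V$ with one finger attached along a boundary arc, and is a Jordan domain. It is covered by the open sets $\Delta_\eta$ and $V\setminus\overline{B_0\cup B_m}$, the second of which contains $K_R$. By \eqref{eq:agree}, the formula
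\[
Q:=\begin{cases}\Psi\circ f\circ\Psi^{-1},&\text{on }\Delta_\eta,\\ f,&\text{on }V\setminus\overline{B_0\cup B_m},\end{cases}
\]
defines a quasiregular map $Q:W\to\C$. It vanishes only at $0$, and is holomorphic near every point of $W\setminus\Delta_\eta$.

\emph{Straightening.} On $\Delta_\eta$, let $\mu_\eta$ be the Beltrami coefficient of $\Psi^{-1}$. It is $Q$-invariant, and we may take it to be zero outside $T_1\cup\dots\cup T_m$. If the $Q$-orbit of a point $z$ first enters $\Delta_\eta$ at time $n\geqslant1$, we define $\mu_\eta(z)$ by pulling back under $Q^n$, which equals $f^n$ near $z$. At all other points of $\C$, we set $\mu_\eta:=0$. Then $Q^*\mu_\eta=\mu_\eta$ almost everywhere in $W$. Since these pullbacks are holomorphic, $\|\mu_\eta\|_\infty$ is bounded away from $1$, independently of $\eta$.

We claim that $\mu_\eta\to0$ almost everywhere as $\eta\to0$. For $z\in\C$, let $O(z)$ be the sequence $z,f(z),f^2(z),\dots$, stopped at its first term outside $V\setminus\Delta$, if there is one. This sequence does not depend on $\eta$, and if $\mu_\eta(z)\neq0$, then it meets some $T_j$. If $O(z)$ never stops, then it cannot meet any $T_j$, because $f^{m-j}(T_j)=T_m$ is disjoint from $V\setminus\Delta$. If $O(z)$ stops and misses $\gamma_1\cup\dots\cup\gamma_m$, then it misses every $T_j$ for small $\eta$. The remaining points lie in the iterated preimages of finitely many smooth arcs, and form a set of measure zero. This proves the claim.

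Let $\phi:=\phi^{\mu_\eta}$, and set
\[
\tilde f:=\phi\circ Q\circ\phi^{-1}\quad\text{and}\quad\tilde h:=\phi\circ\Psi\circ h.
\]
Then $\tilde f$ is holomorphic in the simply connected domain $\phi(W)$, and vanishes only at $0$. The map $\tilde h$ is continuous and injective on $\overline{\D}$, is holomorphic in $\D$, fixes $0$, and satisfies $\tilde f(\tilde h(w))=\tilde h(\lambda w)$ for $w\in\D$. Fix $\rho'\in(\rho,R)$. By Lemma~\ref{lem:mrmt}, we have $K_\rho\subseteq\phi(K_{\rho'})\subseteq\phi(W)$ for small $\eta$. Hence $\tilde f$ and $w\mapsto\tilde h(sw)$ form a $\rho$-model, for each $s\in(0,1)$. By the same lemma, as $\eta\to0$ we have $\tilde f\to f$ uniformly on $K_\rho$, $\tilde h\to h$ locally uniformly in $\D$, and
\[
\tilde h(\lambda^jw_0)=\phi(\gamma_j(1))\to\gamma_j(1),\quad\text{for }1\leqslant j\leqslant m.
\]
We obtain models $(f_k,h_k)$ that converge to $(f,h)$ and satisfy (i) by taking $\eta=\eta_k\to0$, and then $s=s_k$ sufficiently close to $1$.

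\emph{Exposed points.} Suppose that $\gamma_j(1)\notin\inter L$, so that $|\gamma_j(1)|\geqslant R$. Let
\[
X:=K_{\rho'}\cup\overline\Delta\cup\gamma_1\cup\dots\cup\gamma_m\subseteq L\cup\gamma_m.
\]
For small $\delta>0$, the slit disc $\chi_j(D(1,2\delta)\setminus[0,1])$ is connected, misses $X$, and meets the connected unbounded set $\C\setminus(L\cup\gamma_m)$. So there is a path from $\gamma_j(1)$ to $\infty$ that first follows $\chi_j([1,1+\delta])$, and then stays a positive distance from $X$. For small $\eta$, this path misses $K_{\rho'}$ and meets $\overline{\Delta_\eta}$ only at $\gamma_j(1)$. Take its image under $\phi$, preceded by the arc $\tilde h([s,1]\lambda^jw_0)$. If $s$ is close enough to $1$, the resulting path misses $K_\rho$, and meets $\tilde h(K_s)$ only at its initial point. This gives (ii).
\end{proof}

A long finger at $z_m$ may fail to have preimages inside $L$. When this happens, the point where a preimage leaves $L$ gives a shorter piece of orbit between two exposed points, and so we can argue by induction.

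\begin{proof}[Proof of Theorem~\ref{thm:extend-disc}]
The exposed points form a non-empty open subset of $\partial\Delta$, so there exist $w_0\in\T$ and $m\geqslant1$ such that $h(w_0)$ and $h(\lambda^mw_0)$ are both exposed. We prove the theorem by induction on $m$, for all models and all $\rho<R<R'$ simultaneously. Assume that it holds for all smaller values of $m$; this is no assumption when $m=1$.

Let $Z$ be the set of points $f^l(c)$, where $1\leqslant l<m$, $f'(c)=0$ and $c,\dots,f^{l-1}(c)\in L$. The sets $Z$ and $\partial\Delta\cap\partial K_R$ are finite. So, after moving $w_0$ slightly, we can assume that the points $z_j:=h(\lambda^jw_0)$, for $0\leqslant j\leqslant m$, avoid both sets. If one of $z_1,\dots,z_{m-1}$ is exposed, then the inductive hypothesis applies. Otherwise, they all lie in $\inter L$.

Choose a smooth regular arc $\gamma_m$ that starts at $z_m$, satisfies condition (a) of Lemma~\ref{lem:surgery}, avoids $Z$, and ends outside $K_{R'}$. Lift it to curves $\gamma_{m-1},\dots,\gamma_1$ with $\gamma_j(0)=z_j$ and $f\circ\gamma_j=\gamma_{j+1}$. While these lifts remain in the compact set $L$, they cannot reach a critical point, because $\gamma_m$ avoids $Z$. So they can be continued until one of them reaches $\partial L$. Hence they exist and satisfy (b) on an interval $[0,t_0]$, with $t_0>0$, where either $t_0=1$, or $\gamma_j(t_0)\in\partial L$ for some $1\leqslant j<m$. When $m=1$ there is nothing to lift, and $t_0=1$.

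If $t_0=1$, then the result follows from Lemma~\ref{lem:surgery}~(i). Otherwise, take $\rho_1\in(\rho,R)$, and apply Lemma~\ref{lem:surgery} to the arcs $t\mapsto\gamma_l(t_0t)$, for $1\leqslant l\leqslant m$, with $\rho_1$ in place of $\rho$. We find that $(f,h)$ is the limit on $K_{\rho_1}$ of $\rho_1$-models $(f_k,h_k)$ for which $h_k(\lambda^jw_0)$ and $h_k(\lambda^mw_0)$ are both exposed. Since $1\leqslant m-j<m$, each $(f_k,h_k)$ is in turn the limit on $K_\rho$ of $\rho$-models whose discs are not contained in $K_{R'}$. A diagonal argument completes the induction.
\end{proof}

It remains to alternate the two extension theorems.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Choose a non-linear function $h_0$, univalent in $D(0,t)$ for some $t>1$, with $h_0(0)=0$ and $|h_0-h_*|<\varepsilon/2$ on $K_r$. Define $f_0(z):=h_0(\lambda h_0^{-1}(z))$ in $h_0(D(0,t))$. Since $\lambda$ is not a root of unity, a comparison of Taylor coefficients shows that $f_0(z)\not\equiv\lambda z$. Take $R_0>0$ with $K_{R_0}\subseteq h_0(\D)$, and set $R_n:=2^nR_0$. Then $(f_0,h_0)$ is an $R_0$-model whose disc is not contained in $K_{R_0}$.

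Suppose that we have an $R_n$-model $(f_n,h_n)$ and a point $w_n\in\D$ with $|h_n(w_n)|>R_n$. Choose $r_n$ and $\varepsilon_n$ such that
\[
\max\{r,|w_n|,1-2^{-n}\}\leqslant r_n<1\quad\text{and}\quad0<2\varepsilon_n<|h_n(w_n)|-R_n,
\]
and also $r_n\geqslant r_{n-1}$ and $\varepsilon_n\leqslant\varepsilon_{n-1}/2$ if $n\geqslant1$. Apply Theorem~\ref{thm:extend-disc} with the radii $R_n/2<R_n<R_{n+1}$, and then Theorem~\ref{thm:extend-f} with the radii $R_n/2<R_{n+1}$. This gives an $R_{n+1}$-model $(f_{n+1},h_{n+1})$, whose disc is not contained in $K_{R_{n+1}}$, such that
\[
|f_{n+1}-f_n|<\varepsilon_n\ \text{ on }K_{R_n/2}\quad\text{and}\quad|h_{n+1}-h_n|<\varepsilon_n\ \text{ on }K_{r_n}.
\]

It follows that $f_n$ converges locally uniformly in $\C$ to an entire function $f$, and $h_n$ converges locally uniformly in $\D$ to a function $h$. These satisfy $f(0)=h(0)=0$, $f'(0)=\lambda$ and
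\begin{equation}\label{eq:conj}
f(h(w))=h(\lambda w),\quad\text{for }w\in\D.
\end{equation}
If $\varepsilon_0$ is small enough, then $|h-h_*|<\varepsilon$ on $K_r$, the function $h$ is not constant, and $f(z)\not\equiv\lambda z$. By Hurwitz's theorem, $h$ is univalent and $f$ vanishes only at $0$. Hence $f(z)=\lambda z\exp g(z)$ for a non-constant entire function $g$ with $g(0)=0$. In particular, $f$ is transcendental.

By \eqref{eq:conj}, the domain $h(\D)$ lies in a Siegel disc $U$ of $f$ with rotation number $\theta$. As the linearising map is unique up to scaling, $h$ extends to a conformal map of $D(0,t')$ onto $U$, for some $t'\geqslant1$. But $|h(w_n)|\geqslant|h_n(w_n)|-2\varepsilon_n>R_n$ for every $n$, so $h$ is unbounded in $\D$. Therefore $t'=1$, and $U=h(\D)$ is unbounded.
\end{proof}

\section{Growth of the examples}\label{sec:growth}

Here we justify the remark after Theorem~\ref{thm:dense}. The principle that very good rational approximations to $\theta$ are incompatible with slow growth of the iterates goes back to Cremer \cite{cremer}, and we claim no novelty for the following form of it. We write $M(R,f):=\max_{|z|=R}|f(z)|$.

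\begin{proposition}\label{prop:growth}
Let $f$ be a non-linear entire function with a linearisable fixed point of multiplier $\lambda$ at $0$. Then there exist $c,R>0$ such that
\[
|\lambda^n-1|\,\bigl(M(R,f^n)+R\bigr)\geqslant c,\quad\text{for }n\in\N.
\]
\end{proposition}
\begin{proof}
Set $d_n(z):=f^n(z)-z$. By linearisability, there exist $\rho,C>0$ such that $M(\rho,d_n)\leqslant C|\lambda^n-1|$ for all $n$. Since $f$ is not injective, there are points $a\neq b$ with $f(a)=f(b)$, and so $d_n(a)-d_n(b)=b-a$. Take $s>\max\{\rho,|a|,|b|\}$ and $R:=s^2/\rho$. By the three circles theorem,
\[
\tfrac14|a-b|^2\leqslant M(s,d_n)^2\leqslant M(\rho,d_n)M(R,d_n)\leqslant C|\lambda^n-1|\bigl(M(R,f^n)+R\bigr).\qedhere
\]
\end{proof}

\begin{example}\label{ex:growth}
Let $\xi$ be an increasing function on $[0,\infty)$ with $\xi(r)\geqslant r$, such as $\xi(r)=\exp e^r$, and let $\xi^n$ be its $n$th iterate. By Baire's theorem, there is a residual set of irrational numbers $\theta$ for which
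\[
\liminf_{n\to\infty}|\lambda^n-1|\,\xi^n(n)=0.
\]
If $M(r,f)\leqslant\xi(r)$ for all large $r$, then, for each $R$, we have $M(R,f^n)\leqslant\xi^n(n)$ for all large $n$. So, by Proposition~\ref{prop:growth}, no non-linear entire function of this growth has a Siegel disc centred at $0$ with such a rotation number. By Theorem~\ref{thm:dense}, some function of faster growth does.
\end{example}

\section{Herman rings in the punctured plane}\label{sec:herman}

Lastly, we prove Theorem~\ref{thm:herman} by Shishikura's method \cite{shishikura} of gluing a Siegel disc to its mirror image. The method places no condition on the rotation number. It yields a self-map of $\C^*$ because we approximated in the exponent, so that our function has no zero other than its fixed point.

\begin{proof}[Proof of Theorem~\ref{thm:herman}]
Let $f$ and $h$ be given by Theorem~\ref{thm:dense}, so that \eqref{eq:conj} holds. We define a quasiconformal homeomorphism $\omega$ of $\C$ as follows. On $h(K_{2/3})$ it equals $2h^{-1}$. It maps the complement of $h(K_{3/4})$ conformally onto the complement of $K_2$. On the annulus in between, which is bounded by analytic curves, it is a smooth interpolation.

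Let $\iota(z):=1/\overline z$, and set
\[
Q:=\begin{cases}\omega\circ f\circ\omega^{-1},&\text{for }|z|\geqslant1,\\
\iota\circ\omega\circ f\circ\omega^{-1}\circ\iota,&\text{for }0<|z|\leqslant1.\end{cases}
\]
Then $Q(z)=\lambda z$ for $3/4\leqslant|z|\leqslant4/3$, so $Q$ is quasiregular. It commutes with $\iota$, and it maps $\C^*$ into $\C^*$ because $f$ vanishes only at $0$.

The map $Q$ is a homeomorphism of the annulus $\mathcal A:=\{z:1/2\leqslant|z|\leqslant2\}$, and is holomorphic near every point outside $Q^{-1}(\mathcal A)$. Let $\mu$ be the Beltrami coefficient of $\omega^{-1}$ on $\{z:1\leqslant|z|\leqslant2\}$, extended to $\mathcal A$ by reflection in $\T$. It is $Q$-invariant, and vanishes near $\T$. Extend $\mu$ to the iterated preimages of $\mathcal A$ by pulling back, and by zero elsewhere. Before it enters $\mathcal A$, an orbit contains at most one point near which $Q$ is not holomorphic. Hence $\|\mu\|_\infty<1$, and $\mu$ is invariant under $Q$ and symmetric under $\iota$.

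By the uniqueness in Lemma~\ref{lem:mrmt}, the map $\phi:=\phi^\mu$ commutes with $\iota$. So $F:=\phi\circ Q\circ\phi^{-1}$ is a holomorphic self-map of $\C^*$ that commutes with $\iota$, and thus preserves $\T$. As $f$ is transcendental, $F$ takes some value on a sequence of points tending to $\infty$. Therefore $\infty$ is an essential singularity of $F$ and, by symmetry, so is $0$.

Near $\T$, the map $\phi$ is conformal and conjugates $z\mapsto\lambda z$ to $F$. By the classification of invariant Fatou components, $\T$ lies in a Siegel disc or a Herman ring of $F$ with rotation number $\theta$. Since $\T$ is not contractible in $\C^*$, this component is a Herman ring.
\end{proof}

\end{document}
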